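# Rigidity and biinterpretability for computable reducibility of equivalence relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the degrees of all equivalence relations on $\omega$ under computable reducibility form a rigid partial order, biinterpretable without parameters with second-order arithmetic. The degrees of $\Delta^0_2$ equivalence relations, and the degrees of ceers modulo finite ceers, are rigid and biinterpretable with first-order arithmetic. Consequently the ceers, and every level of the Ershov hierarchy, are definable from the order alone. We also determine the automorphism group of the degrees of ceers: it is $\mathbb Z^\omega$.

## 1. Introduction

For equivalence relations $R,S$ on $\omega$, write $R\le S$ if some computable $f$ satisfies $xRy\iff f(x)Sf(y)$. Let $\mathbf{ER}$ be the resulting poset of degrees. Its initial segments include $\mathbf{ER}(\Delta^0_n)$, the degrees of $\Delta^0_n$ relations, and $\mathbf{Ceers}$, the degrees of computably enumerable equivalence relations (*ceers*).

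Let $\oplus$ denote disjoint sum, $\mathrm{Id}$ equality, and $\mathrm{Id}_k$ congruence modulo $k$. For ceers, $R\le_{\mathcal I}S$ means that $R\le S\oplus\mathrm{Id}_k$ for some $k$. The corresponding quotient is $\mathbf{Ceers}/\mathcal I$. A relation is *light* if it is above $\mathrm{Id}$, and *dark* if it has infinitely many classes and is not light.

### Previous results

Bazhenov, Mustafa, San Mauro, Sorbi and Yamaleev [BMSSY] studied $\mathbf{ER}(\Delta^0_2)$ through the Ershov hierarchy; see also Ng and Yu [NY]. They found elementary differences from the ceers, and failures of infima and suprema. The strongest results I know on definability and automorphisms are the following.

- Andrews and Sorbi [AS] defined the finite, light and dark degrees in $\mathbf{Ceers}$. They constructed continuum many automorphisms of $\mathbf{Ceers}$. They also showed that an automorphism *which fixes all light degrees* preserves every $\equiv_{\mathcal I}$-class.
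- Andrews, Schweber and Sorbi [ASS] interpreted true arithmetic in $\mathbf{Ceers}$ and $\mathbf{Ceers}/\mathcal I$.
- Andrews, Belin and San Mauro [ABS] defined the finite, light and dark degrees in $\mathbf{ER}$. They showed that its theory is computably isomorphic to second-order arithmetic.

These results do not determine the automorphisms or the definable relations. For that one needs *biinterpretability* in the sense of Slaman and Woodin [SW]. This means an interpretation of arithmetic in the poset for which the map

$$\text{code of }R\ \longmapsto\ \text{degree of }R$$

is definable in the poset. Codes are sets of numbers for $\mathbf{ER}$, and indices for the countable structures. All definitions and interpretations below are without parameters.

### New results

**Theorem A.**

1. $\mathbf{ER}$ is rigid and biinterpretable with second-order arithmetic.
2. $\mathbf{Ceers}/\mathcal I$, and $\mathbf{ER}(\Delta^0_n)$ for each $n\ge2$, are rigid and biinterpretable with first-order arithmetic.
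3. For every Turing ideal containing $\mathbf 0'$, the equivalence relations with Turing degree in that ideal have a rigid degree structure.

**Theorem B.** Every automorphism of $\mathbf{Ceers}$ preserves every $\equiv_{\mathcal I}$-class. The group $\mathrm{Aut}(\mathbf{Ceers})$ consists exactly of the independent shifts of the classes of order type $\mathbb Z$. It is isomorphic to the full product $\mathbb Z^\omega$.

**Corollary C.** A relation on one of the structures in A(1) or A(2) is definable if and only if the corresponding relation on codes is definable in the corresponding arithmetic. In particular:

- the ceers, each Ershov level $\Sigma^{-1}_a$ and $\Pi^{-1}_a$, and the operation $\oplus$ are definable in $\mathbf{ER}$ and in $\mathbf{ER}(\Delta^0_2)$;
- every element of $\mathbf{Ceers}/\mathcal I$ and of $\mathbf{ER}(\Delta^0_n)$, $n\ge2$, is definable.

We do not decide whether a single level $\Sigma^{-1}_a$ with $|a|\ge2$, taken as a poset by itself, is rigid.

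For comparison, the many-one degrees have many automorphisms, while rigidity of the Turing degrees was announced in 2026 [OAI]; see [KH]. Our proof does not use that work.

### Method

We glue certain minimal equivalence relations, called *markers*, onto a given relation. This lets the poset speak about individual classes and about self-reductions.

The main obstacle is uniformity. To say that $S\le X$, we must say that a whole sequence of $X$-classes is computable. We generate the sequence by iterating two self-reductions of $X$. This gives a first-order certificate for $S\le X$, and there are enough certificates to identify every degree.

Coding by gluing minimal degrees, and recognizing finiteness by comparing coded models, follow [ASS]. Obtaining uniformity from finitely many operations is an old idea, found in Mal'cev's numberings of finitely generated algebras [Mal] and in the effective successor models used in [NSS].

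We use the following facts about ceers $X,Y$. All are in [AS], and (K1) is due to [ALMNSS]. A ceer is *universal* if every ceer reduces to it; such ceers exist.

- **(K1)** If $X\oplus Y$ is universal, then $X$ or $Y$ is universal.
- **(K2)** Every self-reduction of a dark ceer hits every class.
- **(K3)** $X\oplus\mathrm{Id}_1\le Y\oplus\mathrm{Id}_1$ if and only if $X\le Y$.
- **(K4)** If a reduction of $X$ to $Y$ misses exactly $k<\omega$ classes, then $Y\equiv X\oplus\mathrm{Id}_k$, where $X\oplus\mathrm{Id}_0=X$.
- **(K5)** $\equiv_{\mathcal I}$ is definable in $\mathbf{Ceers}$.

## 2. Numberings

We treat two cases together.

- **Case C.** $\mathcal K$ is the class of ceers, and $\mathcal D=\mathbf{Ceers}/\mathcal I$.
- **Case G.** $\mathcal K$ is the class of equivalence relations in a fixed Turing ideal containing $\mathbf 0'$, and $\mathcal D$ is its poset of degrees.

"Degree" now means an element of $\mathcal D$, and $[R]$ is the degree of $R$. A degree is *non-top* if it is not the greatest element of $\mathcal D$. A relation is *connected* if it has at least two classes and its only computable unions of classes are $\emptyset$ and $\omega$.

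We use Ershov's language of numberings [Er]. Fix an uncountable set $\Omega$ of *points*. Every injection between countable subsets of $\Omega$ extends to a permutation of $\Omega$.

A *numbering* is a map $\nu:\omega\to\Omega$, with range $|\nu|$. It is *admissible* if its kernel is in $\mathcal K$, and then $[\nu]$ is the degree of its kernel. Write $\nu\sqsubseteq\mu$ if $\nu=\mu\circ f$ for a computable $f$. The join $\nu\vee\mu$ lists $\nu$ on the evens and $\mu$ on the odds.

The *core* of $\nu$ is the set of points whose fibres are noncomputable. A numbering is *trivial* if it has finite range and empty core. Define

$$\nu\preceq\mu\iff\begin{cases}\nu\sqsubseteq\mu\vee\tau\text{ for some trivial }\tau&\text{in Case C},\\ \nu\sqsubseteq\mu&\text{in Case G}.\end{cases}$$

Write $\nu\approx\mu$ if $\nu\preceq\mu\preceq\nu$. A trivial $\tau$ satisfies $\tau\preceq\mu$ whenever $|\tau|\subseteq|\mu|$, and always in Case C. Every numbering $\preceq$ an admissible one is admissible.

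The following facts come directly from the definitions.

- **(F1)** $[\nu]\le[\mu]$ if and only if $g\nu\preceq\mu$ for some permutation $g$ of $\Omega$.
- **(F2)** *Splitting.* If $\nu\preceq\mu_1\vee\dots\vee\mu_k$, then $\nu$ is $\approx$ to a join of pieces $\nu_i\preceq\mu_i$, some of which may be absent. To see this, partition $\omega$ according to the part into which the reduction sends each number.
- **(F3)** If $\nu\preceq\mu$, then $\operatorname{core}\nu\subseteq\operatorname{core}\mu$. Moreover, some computable $f$ satisfies $\nu(n)=\mu(f(n))$ whenever $\nu(n)\in|\mu|$.

An *atom* is a nontrivial admissible $\beta$ such that every $\nu\preceq\beta$ is trivial or $\approx\beta$. Any numbering of degree $[\beta]$ is then $\approx g\beta$ for some $g$. We call it a *copy* of $[\beta]$. By splitting, atoms are *prime*: if $\beta\preceq\mu\vee\mu'$, then $\beta\preceq\mu$ or $\beta\preceq\mu'$.

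- **(F4)** In Case C, suppose that $\beta$ is an atom, $\beta\vee\mu$ is admissible, and $\beta\not\preceq\mu$. Then $|\beta|\cap|\mu|$ is finite. Also, moving finitely many non-core points of $\beta$ to unused points does not change $\beta$ up to $\approx$.

For the first assertion, the restriction of $\beta$ to the c.e. set $\beta^{-1}(|\mu|)$ reduces to $\mu$ by searching, so it must be trivial. The second holds because the fibres being moved are computable.

The *uniform join* of $\xi_0,\xi_1,\dots$ is the numbering $\langle i,n\rangle\mapsto\xi_i(n)$.

**Lemma 2.1 (localization).** Let $\xi$ be the uniform join of the $\xi_i$, and let $\nu\preceq\xi$. Suppose that $p\in\operatorname{core}\nu$ lies in only finitely many $|\xi_i|$. Then, for some $i$ with $p\in|\xi_i|$, there is a nontrivial $\nu'$ with $\nu'\sqsubseteq\nu$ and $\nu'\sqsubseteq\xi_i$. If $\nu$ is an atom, then $\nu\preceq\xi_i$.

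*Proof.* Let $C_i$ be the computable set of numbers that the reduction sends into the $\xi_i$ part. The fibre $\nu^{-1}(p)$ is the union of a computable set and finitely many sets $\nu^{-1}(p)\cap C_i$. One of these is noncomputable. Restrict $\nu$ to that $C_i$. ∎

For an atom $\beta$, let $H(\beta)$ be the group of permutations of its core induced by those $g$ with $g\beta\approx\beta$.

**Definition.** A *marker* is the degree of an atom $\beta$ with exactly two core points and with $H(\beta)$ trivial. In Case G we also require that $\beta$ have no other points.

Since $H(\beta)$ is trivial, the cores of any two copies of a marker are canonically matched. Thus a marker has two *ends*, each realized by one point in every copy. Ends are respected by permutations and by $\approx$. An *orientation* calls one end the *tail* and the other the *head*.

## 3. A supply of atoms and connected relations

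The next lemma is a variation on the constructions of dark minimal ceers and strong minimal covers in [AS].

**Lemma 3.1 (Case C).** Let $Z$ be a non-universal ceer.

(a) For $k=1,2$ there is an atom with exactly $k$ core points whose degree is not below $[Z]$. Its kernel is dark and has infinitely many computable classes. For $k=2$ its degree is a marker. The construction is uniform in $Z$.

(b) There is a connected ceer $E$ with $[Z]<[E]$ such that every degree strictly below $[E]$ is below $[Z]$.

*Proof.* Let $U$ be universal. By (K1), $Z^*=Z\oplus\mathrm{Id}$ is not universal. Put $R=\mathrm{Id}_k$ in (a), and $R=Z$ in (b). We enumerate a ceer $E$, starting from $R\oplus\mathrm{Id}$. A class is *old* if it contains an even number, and *new* otherwise.

Order the requirements below in type $\omega$. Each has a *threshold*, initially at least its position in the list. A class is *free* for a requirement if it is new and all its elements exceed the threshold.

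A requirement only ever merges a class free for it into another class. This does not change $E$ on the set consisting of the evens and the numbers up to the threshold. In particular, $R\le E$.

At stage $s$, the highest-priority ready requirement among the first $s$ acts. It then restarts all lower-priority requirements and raises their thresholds above every number mentioned in an action so far. A *fresh* number is an odd number above all mentioned numbers and above the acting requirement's threshold.

- $N_e$ holds a list $x_0,\dots,x_{l-1}$, initially empty. It is ready if $\varphi_e$ has converged on the list and the current approximations satisfy $x_iEx_j\iff\varphi_e(x_i)Z^*\varphi_e(x_j)$ for all $i,j<l$. It appends a fresh $x_l$. It then merges the classes of $x_i$ and $x_j$ for all $i,j\le l$ such that $iUj$ has been enumerated.
- $P_{e,j}$ has threshold at least $j$. It is ready if $W_e$ currently misses $[j]_E$ but meets a free class. It merges that class into $[j]_E$. In (b) we use all $P_{e,j}$. In (a), for odd $j$, we use only those with $e<j$, and they are ready only while $j$ is the least element of a new class. For even $j$ we use them all.
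- $Q_e$ is used only in (a) with $k=2$. It first acts by choosing a fresh $n$. If $\varphi_e(n)$ converges, it acts again. It merges $[n]_E$ into $[2]_E$ if $\varphi_e(n)\in[2]_E$, and into $[0]_E$ otherwise.

A requirement's witnesses remain in classes free for it until it uses them or is restarted. After its last restart, a $P$- or $Q$-requirement acts at most twice.

Suppose that $N_e$ acts infinitely often after its last restart. Then $i\mapsto x_i$ is computable, and
$$iUj\iff x_iEx_j\iff\varphi_e(x_i)Z^*\varphi_e(x_j).$$
This makes $Z^*$ universal, a contradiction. By induction, every requirement acts finitely often.

Since $N_e$ is eventually never ready, $\varphi_e$ does not reduce $E$ to $Z^*$. Hence $[E]\not\le[Z]$, and $E$ has infinitely many new classes. If $W_e$ meets infinitely many new classes, it meets one that is permanently free for $P_{e,j}$. It therefore meets $[j]_E$, subject in (a) to the stated restrictions on $e$ and $j$.

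*Verification of (b).* A c.e. set meeting infinitely many new classes meets every class. Applying this to a computable union of classes or to its complement shows that $E$ is connected.

The range of any reduction into $E$ meets either all classes or only finitely many new ones. In the first case the reduction can be inverted by searching. In the second, searching gives a reduction into some $Z\oplus\mathrm{Id}_m$.

*Verification of (a).* A c.e. set meeting infinitely many classes meets all old classes and all but finitely many new ones. By searching, any numbering $\beta$ with kernel $E$ is therefore an atom. Also $E$ is dark, since an infinite c.e. transversal could be split into two. No old class is computable, since its complement would be a c.e. set meeting infinitely many classes and missing it.

Consider a final new class with least element $j$. A merge involving the class of $j$ is performed by a requirement with threshold below $j$, or by some $P_{e,j}$ with $e<j$. There are finitely many such merges, and each adds a finite set. So new classes are finite, and the core consists of the $k$ old classes.

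Finally, let $k=2$. By (F3), a nonidentity element of $H(\beta)$ gives a total $\varphi_e$ mapping $[0]_E$ into $[2]_E$ and $[2]_E$ into $[0]_E$. Requirement $Q_e$ prevents this. ∎

For Case G we take quotients of a dark minimal ceer, as in [BMSSY, §2].

**Lemma 3.2 (Case G).** Let $Z\in\mathcal K$, let $2\le k\le\omega$, and let $(p_i)_{i<k}$ be distinct points. Uniformly in $Z\oplus\emptyset'$ we can compute a surjection $h:\omega\to k$ such that $\gamma(n)=p_{h(n)}$ is an atom with connected kernel and $[\gamma]\not\le[Z]$. If $k=2$, then $[\gamma]$ is a marker.

*Proof.* Let $M$ be the ceer constructed in Lemma 3.1(b) from $\mathrm{Id}_1$. It is connected and has infinitely many classes. Every c.e. set meeting infinitely many $M$-classes meets all of them.

We make $h$ constant on $M$-classes, assigning values to finitely many classes at each step. At step $e$:

1. Give the class of $e$ a value if it has none. If $e<k$, give an unassigned class the value $e$.
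2. Take $m,n$ in distinct unassigned classes. If $\varphi_e(m)$ and $\varphi_e(n)$ converge, assign values so that $h(m)=h(n)$ exactly when $\varphi_e(m)$ and $\varphi_e(n)$ are not $Z$-equivalent.
3. Take $n$ in an unassigned class. If $\varphi_e(n)$ converges, arrange that $h(n)=h(\varphi_e(n))$.

The kernel of $\gamma$ is connected because $M$ is. Consider $\gamma\circ f$ with $f$ computable. If $f$ hits finitely many $M$-classes, then $\gamma\circ f$ is trivial. Otherwise $f$ hits all of them, and $\gamma\sqsubseteq\gamma\circ f$ by searching. So $\gamma$ is an atom.

Step 2 gives $[\gamma]\not\le[Z]$. When $k=2$, step 3 makes $H(\gamma)$ trivial. ∎

In particular, every degree is non-top in Case G. We can iterate either lemma, each time adding the previous markers to $Z$ as summands. In Case C the sums remain non-universal by (K1). This gives:

**(M)** For every non-top $x$, infinitely many markers are not below $x$. There is also an infinite sequence of distinct markers whose copies and ends are given uniformly c.e. in Case C, and uniformly computably in $\emptyset'$ in Case G.

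**Lemma 3.3.** Suppose that $[R]$ is neither least nor greatest. There are connected $E,G\in\mathcal K$ of non-top degree such that $[R]$ is the greatest degree below $[E]$ and not above $[G]$.

*Proof.* In Case C, take $E=G$ from Lemma 3.1(b) with $Z=R$. If $[E]$ were greatest, it would be the only degree not below $[R]$, contrary to (M).

In Case G, let $\rho$ have kernel $R$, and list its points in order of first appearance. Lemma 3.2 with $Z=R$ gives an atom $\gamma$ with $|\gamma|=|\rho|$. Let $G=\ker\gamma$ and $E=\ker(\rho\vee\gamma)$. Both are connected and computable in $R\oplus\emptyset'$.

If $\nu\sqsubseteq\rho\vee\gamma$ and $[\gamma]\not\le[\nu]$, then the piece of $\nu$ under $\gamma$ is trivial. Its range lies in $|\rho|$, so $\nu\sqsubseteq\rho$. ∎

## 4. Speaking about points

### Markers are definable

Suppose that atoms $\beta_1,\dots,\beta_k$ have distinct degrees and an admissible join. By primeness, every atom under the join is $\approx$ some $\beta_i$. Hence the join represents a minimal upper bound of the $[\beta_i]$. Conversely, every upper bound lies above such a join of copies. So these joins give exactly the minimal upper bounds.

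Let $T(a,b)$ be the set of minimal upper bounds of $a$ and $b$, and let $N(a,b)$ be its cardinality.

**Lemma 4.1.** The set of markers is definable.

*Proof.* Let $a=[\alpha]$ and $b=[\beta]$ be distinct degrees of atoms, assumed in Case G to have two points each. We claim:

$(*)$ $T(a,b)$ is in bijection with the $H(\alpha)\times H(\beta)$-orbits of finite partial bijections from $\operatorname{core}\alpha$ to $\operatorname{core}\beta$.

By (F4), we may assume that two copies overlap only in finitely many points, each in both cores. Such an overlap determines the kernel of their join, and every such overlap is admissible. Changing it by $H(\alpha)\times H(\beta)$ amounts to replacing the copies by $\approx$-equivalent ones. Conversely, a permutation witnessing that two joins have the same degree carries each atom to the corresponding atom, up to $\approx$. This proves $(*)$.

*Case G.* A degree with exactly two strict predecessors is either $[\mathrm{Id}_3]$ or the degree of a nontrivial two-point numbering $\beta$. In the latter case $\beta$ is an atom. Indeed, a nontrivial $\nu\sqsubseteq\beta$ has the same degree, so $g\beta\sqsubseteq\nu\sqsubseteq\beta$ for some $g$. Since $g$ permutes the two points, $\beta=g^2\beta\sqsubseteq g\beta\sqsubseteq\nu$.

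For such $\beta$ we have $N([\mathrm{Id}_3],[\beta])=1$, because adding one new point to $\beta$ gives the least upper bound. There are seven partial bijections between two-element sets. So the markers are exactly the degrees $a$ with exactly two strict predecessors such that $N(a,b)=7$ for another such degree $b$.

*Case C.* A minimal nonzero degree other than $[\mathrm{Id}]$ is dark. Any numbering $\beta$ of that degree is an atom. To see this, let $\nu\sqsubseteq\beta$ be nontrivial. Then $\ker\beta\le\ker\nu\oplus\mathrm{Id}_k$ for some $k$. If $\nu$ omitted infinitely many points of $\beta$, this would give a self-reduction of $\ker\beta$ missing a class, contrary to (K2). So $\nu$ omits finitely many points, and $\beta\preceq\nu$ by searching.

For such $\beta$ we have $N([\mathrm{Id}],[\beta])=1$. Indeed, in any ceer a computable transversal meets only finitely many classes of an embedded dark ceer. So $\ker\beta\oplus\mathrm{Id}$ gives the least upper bound.

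Call a minimal nonzero degree $a$ a *candidate* if there are minimal nonzero $u,v$, with $a,u,v$ distinct, such that
$$N(u,v)=2,\qquad N(u,a)=N(v,a)=3.$$
None of these degrees can be $[\mathrm{Id}]$. By $(*)$, one of $u,v$ has exactly one core point, so the core of $a$ has exactly two orbits. Conversely, every atom with two core orbits gives a candidate, by two applications of Lemma 3.1(a) with $k=1$.

Between two candidates there is one orbit of partial bijections of size zero, and there are four of size one. At least two orbits of size two use both core orbits on both sides. If some core orbit has more than one point, there is a further orbit of size two. Thus $a$ is a marker exactly when it is a candidate and $N(a,b)=7$ for another candidate $b$. ∎

### Configurations

Let $F$ be a finite set of markers. A degree, or a numbering of that degree, is *$F$-free* if no member of $F$ is below it. A *configuration on $F$* is an admissible numbering
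$$\eta=\xi\vee\bigvee_{b\in F}\beta_b,$$
where $\xi$ is $F$-free, $\beta_b$ is a copy of $b$, and the ends of each $\beta_b$ lie in $|\xi|$. Its *base* is $[\xi]$. Its *pattern* records which ends coincide.

Given an admissible $F$-free $\xi$, we may *place* each $b\in F$ on any ordered pair of distinct points of $\xi$, using unused points for the rest of its copy. The result is a configuration, since only finitely many classes have been glued.

**Lemma 4.2 (comparison).** Let $\eta=\xi\vee\bigvee_F\beta_b$ and $\eta'=\xi'\vee\bigvee_{F'}\beta'_b$ be configurations. Suppose that $F\subseteq F'$ and that $\xi$ is $F'$-free. Then $[\eta]\le[\eta']$ if and only if some permutation $g$ satisfies $g\xi\preceq\xi'$ and carries the ends of each $\beta_b$ to the corresponding ends of $\beta'_b$.

*Proof.* Suppose that $g\eta\preceq\eta'$. By primeness, $g\beta_b\approx\beta'_b$ for $b\in F$. Split $g\xi$ along the joinands of $\eta'$. Its pieces under markers are trivial, because $\xi$ is $F'$-free. These pieces are $\preceq\xi'$: in Case G their points are ends, which lie in $|\xi'|$. Hence $g\xi\preceq\xi'$.

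Conversely, let $g$ be given, and choose permutations $h_b$ with $h_b\beta_b\approx\beta'_b$. Each $h_b$ agrees with $g$ on the ends of $\beta_b$. By (F4), we may assume that the non-core points of each $\beta_b$ lie in no other joinand of $\eta$. Likewise, we may assume that their $h_b$-images avoid $|g\xi|$ and all $|h_c\beta_c|$ with $c\ne b$.

Now $g$ on $|\xi|$ and the $h_b$ on $|\beta_b|$ combine into an injection. It extends to a permutation $h$ with $h\eta\preceq\eta'$. ∎

Take $\xi$ trivial, with range the set of ends. Lemma 4.2 then shows that the minimal upper bounds of $F$ correspond bijectively to the possible patterns. These are the equivalence relations on the ends that keep the two ends of each marker apart.

For distinct markers $a,b$, call the elements of $T(a,b)$ *types*. If $a,b\in F$, exactly one type in $T(a,b)$ lies below a configuration on $F$, namely the restriction of its pattern.

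**Lemma 4.3.** The set of ends of markers is interpretable in $\mathcal D$. The relation "the type $t$ glues these two ends" is definable.

*Proof.* Let the *size* of a type be the number of glued pairs. A type $t\in T(a,b)$ of size $j$ has $m=4-j$ distinct end points. For a third marker $c$, the number of patterns on $\{a,b,c\}$ extending $t$ is
$$m(m-1)+2m+1.$$
This is $21,13,7$ for $j=0,1,2$. So size is definable by counting minimal upper bounds.

A size-one type $s\in T(a,c)$ *names* the end of $a$ that it glues. Let $s'\in T(a,d)$ be another name, with $c\ne d$. The two name the same end exactly when no pattern on $\{a,c,d\}$ extends $s$, $s'$ and the size-zero type of $T(c,d)$. Two names with $c=d$ are compared through a third name.

Finally, let $s\in T(a,c)$ and $s'\in T(b,d)$ name ends of $a$ and $b$, with $a,b,c,d$ distinct. A type $t\in T(a,b)$ glues these ends exactly when no pattern on $\{a,b,c,d\}$ extends $t,s,s'$ and the size-zero type of $T(c,d)$. ∎

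**Lemma 4.4.** A degree $y$ is the degree of a configuration on $F$ if and only if, for each $b\in F$:

> $b\le y$, and $y$ lies below a minimal upper bound of $b$ and some degree $x\not\ge b$.

*Proof.* Assume the condition. A minimal upper bound of $b$ and $x\not\ge b$ is represented by the join of a $\{b\}$-free numbering and a copy of $b$. By splitting, the same form holds, up to $\approx$, for every numbering whose degree lies between $b$ and $y$.

Start with a numbering of degree $y$, and split off the members of $F$ one at a time. By primeness, those not yet removed remain below the remainder. Finally, join the last remainder with a trivial numbering of all the ends. This gives a configuration.

Conversely, let $y$ be the degree of a configuration on $F$, and let $b\in F$. Regard it as a configuration $\zeta\vee\beta$ on $\{b\}$. The degree $[\zeta]$ is non-top, so (M) gives a marker $c\ne b$ not below it. Place a copy $\gamma$ of $c$ on the ends of $\beta$, and put
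$$x=[\zeta\vee\gamma],\qquad z=[\zeta\vee\gamma\vee\beta].$$
Then $b\not\le x$ and $y\le z$.

Suppose that $b,x\le z'\le z$. By splitting, $z'$ is the degree of a configuration $\zeta'\vee\gamma\vee\beta$ with $\zeta'\preceq\zeta$. Since $x\le z'$, Lemma 4.2 gives a $g$ with $g\zeta\preceq\zeta'$ that fixes both ends of $\gamma$. These are also the ends of $\beta$, so Lemma 4.2 gives $z\le z'$. Hence $z$ is a minimal upper bound of $b$ and $x$. ∎

Let $z=[\xi\vee\bigvee_F\beta_b]$ be the degree of a configuration, and let $A\subseteq F$. Put
$$z|A=\Big[\xi\vee\bigvee_{b\in A}\beta_b\Big].$$
By splitting, this is the greatest $(F\setminus A)$-free degree below $z$. So it is definable from $z$, $F$ and $A$. In particular, the base $z|\emptyset$ is definable. We write $z|a$ for $z|\{a\}$.

Let $e$ be an oriented marker. An *$e$-edge of $\xi$* is the pair (tail, head) of a copy $\varepsilon$ of $e$ with $\varepsilon\preceq\xi$. Both of its points lie in $\operatorname{core}\xi$. If $g\xi\preceq\xi'$, then $g$ carries $e$-edges of $\xi$ to $e$-edges of $\xi'$.

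**Lemma 4.5.** Let $z$ be as above. Let $a,b\in F$ be distinct oriented markers, and let $e\notin F$ be an oriented marker. The following statements are expressible in $\mathcal D$.

1. *$a$ lies on an $e$-edge:* the ordered pair of ends of $\beta_a$ is an $e$-edge of $\xi$.
2. *$a$ moves to $b$:* some $g$ with $g\xi\preceq\xi$ carries the ordered pair of ends of $\beta_a$ to that of $\beta_b$.

*Proof.* By primeness, (1) holds exactly when $z$ is above the type in $T(a,e)$ that glues tail to tail and head to head.

Statement (2) holds exactly when some configuration on $\{a,b\}$, gluing tail to tail and head to head, has a degree $z'$ with
$$z|a\le z'\quad\text{and}\quad z'|b\le z|b.$$
Given such a $z'$, compose the two permutations supplied by Lemma 4.2. Given (2), obtain $z'$ by placing both $a$ and $b$ on the ends of $\beta_a$ in $\xi$. ∎

## 5. Arithmetic

A *disjoint sum* of numberings is a uniform join of permuted versions of them with pairwise disjoint ranges. By Lemma 2.1, a marker below a disjoint sum of markers is one of the summands. Similarly, a type of positive size below a disjoint sum of types is one of the summands. This is because both of its atoms lie under the summand containing their shared end.

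**Lemma 5.1.** $\mathcal D$ interprets $(\mathbb N,+,\times)$. It also interprets quantification over finite sets and finite sequences of distinct oriented markers, with sequences indexed by this copy of $\mathbb N$. In $\mathbf{ER}$, the interpretation extends to full second-order arithmetic.

*Proof.* For distinct markers, write $a\sim_r b$ if some size-two type in $T(a,b)$ is below $r$. A triple of degrees $(u,r,s)$ *codes* the following relation on markers:
$$\{(a,b):\text{ some marker }m\le u\text{ satisfies }a\sim_r m\text{ and }b\sim_s m\}.$$
A *coded set* is the domain of a coded relation.

Every finite relation is coded. Choose a different unused marker $m_{ab}$ for each of its pairs. Let $u$ be the disjoint sum of the $m_{ab}$. Let $r$ be a disjoint sum of size-two types, one from each $T(a,m_{ab})$, and define $s$ similarly using $T(b,m_{ab})$.

Applying the same construction to the uniform sequence $(b_n)$ in (M) codes the infinite successor function $b_{2n}\mapsto b_{2n+2}$. Here $b_{2n+1}$ serves as the auxiliary marker. Uniformity makes the three sums admissible.

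We claim that a coded set $A$ is finite if and only if:

> for every coded injective, non-surjective function $f:M\to M$, there is a coded injection of $A$ into a coded proper subset of $M$ closed under $f$-preimages.

If $A$ is finite, use a long enough finite initial part of the orbit of an element outside the range of $f$. For the converse, use the successor function above, whose proper preimage-closed subsets are finite.

We can therefore quantify over exactly the finite sets and finite binary relations on the infinite set of markers. Interpret $\mathbb N$ as the finite sets modulo bijection. Addition is given by disjoint union. Multiplication is given by a set with two projections that identify it with a product.

A sequence of distinct markers is a finite linear order, whose $j$th member is the one with $j$ predecessors. An orientation of a finite set $F$ is coded by a marker $c\notin F$ and a degree above exactly one size-one type in each $T(a,c)$, $a\in F$. That type names the tail of $a$. Disjoint sums supply every orientation.

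In $\mathbf{ER}$, code a subset of $\mathbb N$ as $\{n:f^n(a)\in A\}$, where $f:M\to M$ is a coded function, $a\in M$, and $A$ is a coded set. We may require $f$ to be injective and $a$ to lie outside its range, so that iteration is expressed by sequences of distinct markers. Every subset of $\mathbb N$ occurs, because all countable disjoint sums are admissible. ∎

From now on, the definitions of §4 are first-order uniformly in the finite set $F$.

## 6. Certificates

Given oriented markers $e_0,e_1,e_2$, a *walk* in $\xi$ with word $i_1\cdots i_k$ is a sequence of points $r_0,\dots,r_k$ in which each $(r_{j-1},r_j)$ is an $e_{i_j}$-edge. Put
$$w_n=0^n\,1\,0^n\,2.$$

**Definition.** Let $S$ be an equivalence relation. The set $\mathrm{Cert}(S)$ consists of the non-top degrees $[\xi]$ for which there are oriented markers $e_0,e_1,e_2$, points $p,q$, and permutations $g_0,g_1$ with the following properties.

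- **(W1)** For $i=0,1$, we have $g_i\xi\preceq\xi$, and $(p,g_ip)$ is an $e_i$-edge. Also, $(p,q)$ is an $e_2$-edge.
- **(W2)** For all $n,m$, any two walks from $p$ with words $w_n$ and $w_m$ end at the same point if and only if $nSm$.

**Proposition 6.1 (definability).** A single formula defines $\mathrm{Cert}(S)$ in $\mathcal D$, using a predicate for $S$ on the interpreted $\mathbb N$.

*Proof.* The formula says of $x$ that there are oriented markers $e_0,e_1,e_2$, and the degree $z$ of a configuration with base $x$ on five further oriented markers $a,a_0,a_1,b_0,b_1$, satisfying two conditions.

1. The marker $a$ lies on an $e_2$-edge. For $i=0,1$, the marker $b_i$ lies on an $e_i$-edge from the tail of $a$ to the tail of $a_i$, and $a$ moves to $a_i$.
2. Let $n,m\in\mathbb N$. Let $z'$ be the degree of a configuration on a finite set of oriented markers containing $a$, with $z'|a=z|a$. Suppose that two sequences of its markers lie along walks from the tail of $a$, with words $w_n$ and $w_m$. Then their last heads coincide if and only if $nSm$.

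This is first-order by §§4–5.

Let $\xi$ be the base numbering of a configuration of degree $z$, with $a$ on $(p,q)$. Its degree is non-top, since $a$ is not below it. Condition 1 gives (W1). Conversely, given (W1) for a non-top $[\xi]$, use (M) to place five markers on
$$(p,q),\quad(g_0p,g_0q),\quad(g_1p,g_1q),\quad(p,g_0p),\quad(p,g_1p).$$
This gives condition 1.

It remains to see that condition 2 is equivalent to (W2). By (M), unused markers can be placed along any two walks in $\xi$. So condition 2 implies (W2).

In the other direction, let $z'$ have base numbering $\xi'$, with $z'|a=z|a$. Lemma 4.2 gives a permutation $g$ with $g\xi'\preceq\xi$ that carries the tail of $a$ to $p$. It carries walks to walks with the same words, and it preserves equality and inequality of their endpoints. So (W2) implies condition 2. ∎

**Proposition 6.2 (soundness).** If $S\in\mathcal K$ and $x\in\mathrm{Cert}(S)$, then $[S]\le x$.

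*Proof.* Let $\xi$ witness that $x\in\mathrm{Cert}(S)$. For a binary word $u=u_1\cdots u_k$, put $g_u=g_{u_1}\circ\dots\circ g_{u_k}$. Then $g_u\xi\preceq\xi$.

Apply $g_u$ to the edges in (W1). We find that $(g_up,g_{ui}p)$ is an $e_i$-edge for $i=0,1$, and that $(g_up,g_uq)$ is an $e_2$-edge. Hence
$$r_n=g_0^{\,n}g_1g_0^{\,n}q$$
is the endpoint of a walk from $p$ with word $w_n$. By (W2), $r_n=r_m$ if and only if $nSm$.

By (F3), each $g_i$ maps $\operatorname{core}\xi$ into itself, and is induced there by a computable function on indices. Iterating these two functions on an index of $q$, we compute an index of $r_n$ from $n$. This reduces $S$ to $\ker\xi$. ∎

**Proposition 6.3 (completeness).** Let $R,S\in\mathcal K$. Suppose that $R$ is connected, $[R]$ is non-top, and $[R]\not\le[S]$. Then some $x\in\mathrm{Cert}(S)$ satisfies $[R]\not\le x$.

*Proof.* **Generating $S$ by two injections.** Let
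$$V=\omega\ \sqcup\ \big((\omega/S)\times\mathbb Z\times\omega\big),$$
regarded as a subset of $\Omega$. Let $\theta$ be its natural numbering. The kernel of $\theta$ is a computable disjoint sum of one-class relations and copies of $S$. Define $f_0,f_1:V\to V$ by
$$\begin{aligned}f_0(n)&=n+1,& f_0(c,k,j)&=(c,k+1,j),\\ f_1(n)&=([n]_S,-n,0),& f_1(c,k,j)&=(c,k,j+1).\end{aligned}$$
Both maps are injective and computable on $\theta$-indices. For a binary word $u=u_1\cdots u_k$, put $q_u=f_{u_1}\circ\dots\circ f_{u_k}(0)$. Then
$$f_i(q_u)=q_{iu},\qquad q_{0^n10^n}=([n]_S,0,0).\tag{1}$$

**The numbering.** By (M), choose distinct markers $e_0,e_1,e_2$ not below $[R]$. Fix an orientation and a representing atom for each. Take distinct points $p_u\notin V$, one for each binary word $u$. For each $u$, place three copies of the fixed atoms:

- a copy of $e_0$ on $(p_u,p_{u0})$;
- a copy of $e_1$ on $(p_u,p_{u1})$;
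- a copy of $e_2$ on $(p_u,q_u)$.

The non-core points of each copy are used nowhere else. Let $\xi$ be the uniform join of $\theta$ and all these copies. Its kernel is c.e. in Case C. In Case G it is computable from $S$ and the kernels of the three atoms. So $\xi$ is admissible.

**Verification of (W1).** Put $p=p_\emptyset$ and $q=q_\emptyset$. Let $g_i$ act as $f_i$ on $V$, and send $p_u$ to $p_{iu}$. Let it send the three copies placed for $u$ to those placed for $iu$, index by index. By (1), this is well defined. It is injective and computable on indices, so it extends to a permutation with $g_i\xi\sqsubseteq\xi$. This gives (W1).

**Verification of (W2).** Each $p_u$ lies on at most four placed copies. By Lemma 2.1, any atom $\preceq\xi$ with $p_u$ in its core is $\approx$ one of them. So the only $e_i$-edge with tail $p_u$ is the one we placed. The unique walk from $p$ with word $w_n$ therefore ends at $q_{0^n10^n}$. Now (1) gives (W2).

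**Verification that $[R]\not\le[\xi]$.** Suppose that $\rho\preceq\xi$ has kernel $R$. Since $R$ is connected, all points of $\rho$ are core points. By (F3), $\rho=\xi\circ f$ for a computable $f$.

Suppose that some point of $\rho$ lies outside $V$. It lies on only finitely many placed copies. By Lemma 2.1, some nontrivial numbering lies under both $\rho$ and a copy of some $e_i$. Then $e_i\le[R]$, contrary to our choice. Hence $|\rho|\subseteq V$.

It follows that if $f(n)$ is an index in a placed copy, then that copy is the $e_2$-copy for some $u$, and $\rho(n)=q_u$. We can compute $u$ from $f(n)$, and a $\theta$-index of $q_u$ from $u$. Therefore $\rho\sqsubseteq\theta$.

By connectedness, $\rho$ lies in a single summand of $\theta$. So $R\le S$, a contradiction.

Thus $[R]\not\le[\xi]$. In particular $[\xi]$ is non-top, so $[\xi]\in\mathrm{Cert}(S)$. ∎

## 7. Proof of Theorem A and Corollary C

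Let $R\in\mathcal K$ be connected and of non-top degree. We claim that, for every $y\in\mathcal D$,
$$[R]\le y\iff\forall S\in\mathcal K\ \Big[\big(\forall x\in\mathrm{Cert}(S)\ \ y\le x\big)\Rightarrow[R]\le[S]\Big].\tag{2}$$

Suppose that $[R]\le y$ and $[R]\not\le[S]$. Proposition 6.3 gives an $x\in\mathrm{Cert}(S)$ that is not above $[R]$, and hence not above $y$. This proves the forward implication.

Conversely, assume the right side, and choose $S$ of degree $y$. By Proposition 6.2, $y$ is below every member of $\mathrm{Cert}(S)$. So $[R]\le[S]=y$. This proves (2).

**Rigidity.** An automorphism $\pi$ of $\mathcal D$ acts trivially on the interpreted $(\mathbb N,+,\times)$. By Proposition 6.1, it preserves $\mathrm{Cert}(S)$ for every $S$. By (2), it preserves the upper cone of each connected non-top $[R]$, and so it fixes $[R]$. It also fixes the least element, and the greatest if there is one. By Lemma 3.3, it fixes every degree. This proves all the rigidity assertions.

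**Biinterpretability.** Let $\mathcal D$ be one of the structures in A(1) or A(2). The following properties of codes are expressible in the interpreted arithmetic: coding a member of $\mathcal K$, being connected, and satisfying $[R]\le[S]$.

By Proposition 6.1, the right side of (2) is therefore a formula about $y$ and a code of $R$. Its least solution $y$ is $[R]$. This defines the degree map on connected relations of non-top degree.

For an arbitrary code $R$, arithmetic tells us whether $[R]$ is least or greatest, and in those cases the degree is definable directly. Otherwise, $x=[R]$ if and only if there are codes of connected relations $E,G$ of non-top degree such that:

- arithmetic says that $R,E,G$ satisfy the conclusion of Lemma 3.3;
- $x$ is the greatest degree below $[E]$ and not above $[G]$.

The second clause uses the part of the degree map already defined. Thus the whole degree map is definable.

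In the other direction, arithmetic interprets $\mathcal D$ through codes. It identifies the copy of arithmetic inside $\mathcal D$ with itself by recursion along the successor relation. This proves Theorem A. ∎

Corollary C follows by translating formulas through the degree map. For its first application, note that for a fixed notation $a$ the $\Sigma^{-1}_a$ sets have a uniformly $\Delta^0_2$ listing [BMSSY, §1]. So membership in $\Sigma^{-1}_a$, or in $\Pi^{-1}_a$, is an arithmetical property of codes. ∎

## 8. Proof of Theorem B

For a ceer $X$, write $X^{+k}=X\oplus\mathrm{Id}_k$. Consider a reduction $X\le Y^{+k}$. There are two alternatives.

1. It misses infinitely many classes. Then $X^{+m}\le Y^{+k}$ for every $m$. By (K3), $X^{+m}\le Y$ for every $m$.
2. It misses finitely many classes. Then $X^{+j}\equiv Y^{+k}$ for some $j$, by (K4).

In particular, $X<_{\mathcal I}Y$ implies $X\le Y$. So $\mathbf{Ceers}$ is the lexicographic sum of its $\equiv_{\mathcal I}$-classes over $\mathbf{Ceers}/\mathcal I$.

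If a class contains an $X$ with $X^{+1}\le X$, then it is a single degree, by (K3). Otherwise, alternative 1 cannot occur within the class. Any two of its degrees then differ by finitely many applications of the strictly increasing map $X\mapsto X^{+1}$. So the class is a chain of type $\omega$ or $\mathbb Z$.

By (K5), every automorphism of $\mathbf{Ceers}$ induces one of $\mathbf{Ceers}/\mathcal I$. By Theorem A, the induced automorphism is the identity. Hence the original automorphism fixes the singleton classes and the $\omega$-chains pointwise, and shifts each $\mathbb Z$-chain. Conversely, any independent choice of shifts is an automorphism of the lexicographic sum.

It remains to count the $\mathbb Z$-chains. Iterating Lemma 3.1(a) gives infinitely many pairwise $\mathcal I$-inequivalent dark ceers $X$, each with infinitely many computable classes. By (K2), the class of such an $X$ is not a singleton. For every $k$, merging $k$ computable classes into another class gives a ceer $X_k$ with $X\equiv X_k^{+k}$. So the class of $X$ has type $\mathbb Z$.

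There are therefore countably infinitely many $\mathbb Z$-chains, and $\mathrm{Aut}(\mathbf{Ceers})\cong\mathbb Z^\omega$. ∎
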